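\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\def\R{\mathbb R}\def\C{\mathbb C}\def\N{\mathbb N}\def\Z{\mathbb Z}
\def\E{\mathbb E}\def\P{\mathbb P}
\def\Nc{\mathcal N}\def\Lc{\mathcal L}\def\Mc{\mathcal M}
\def\Ec{\mathcal E}\def\Pc{\mathcal P}\def\Dc{\mathcal D}
\def\br{{\mathbf r}}\def\Ht{\widetilde H}\def\eps{\varepsilon}
\def\grad{\overline\nabla}

\title[The Szeg\H{o} flow of the log-correlated field]{On the circle, the log-correlated Gaussian field carries a unique Szeg\H{o} flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

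\begin{abstract}
We prove that the Wick-ordered cubic Szeg\H{o} equation, started from the holomorphic log-correlated Gaussian field on the circle, has a unique global flow, and that this flow preserves the law of the field. Burq, Thomann and Tzvetkov had obtained solutions by compactness, a method which gives neither uniqueness nor a flow. We adapt an idea of Chhaibi and Najnudel: the field is the image of independent variables under an inverse nonlinear Fourier transform, here the spectral transform of Hankel operators.

It follows that the whole sequence of Galerkin approximations converges, and that the Fourier coefficients of the solution are real analytic in time. They are given by explicit random trigonometric series, whose basic frequencies have independent exponential spacings.
\end{abstract}

\maketitle
\tableofcontents

\section*{Notation}
\begin{itemize}
\item $L^2_+$ is the Hardy space of the unit disc, with norm $\|\cdot\|$ and a scalar product linear in its first argument. $\Pi$ is the Szeg\H{o} projection and $S$ is multiplication by $z$.
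\item Fourier coefficients are written $\hat f(n)$. We identify $u$ with the sequence $u_n=\hat u(n)$, $n\ge0$, and set $\partial_n=\partial/\partial u_n$, $\bar\partial_n=\partial/\partial\bar u_n$.
\item $h_n=1+\frac12+\dots+\frac1n$ and $c_n=\frac1{n+1}$.
\item The positive constants $C,\eps$ may change from line to line and may depend on fixed integers such as $k,n,p,q,d$. They never depend on the rank $N$, on the cutoffs $J,K$, or on the order $m$ of a time derivative. We write $f\ll g$ for $|f|\le Cg$.
\end{itemize}

\section{Introduction}

Our result relates two objects: an ensemble of rational functions, and a Hamiltonian equation with Gaussian data. Both are best described through Hankel operators, so we begin with these.

\subsection{Hankel operators and their spectral transform}
Given $u$, consider the antilinear operators $Hf=\Pi(u\bar f)$ and $\Ht=S^*H=HS$ on $L^2_+$. They satisfy $\langle Hf,g\rangle=\langle Hg,f\rangle$, $H1=u$ and $\Ht^2=H^2-\langle\cdot,u\rangle u$. Hence
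\begin{equation}\label{traces}
\begin{gathered}
\Ec(u):=\sum_{n\ge0}(n+1)|u_n|^2=\Tr H^2,\\
\|u\|^2=\Tr H^2-\Tr\Ht^2,\qquad
\|u\|_{L^4}^4=2\|Hu\|^2-\|u\|^4=\Tr H^4-\Tr\Ht^4 .
\end{gathered}
\end{equation}
Let $\Mc_N$ be the set of $u$ for which $H$ and $\Ht$ have rank $N$ and the positive eigenvalues of their squares interlace strictly. We list them as $s_1^2>\dots>s_{2N}^2>0$, and put $s_{2N+1}=0$. Odd indices, always written $j$ or $j'$, belong to $H^2$. Even indices, always written $l$, belong to $\Ht^2$. Write the projection of $u$ on the eigenspace of $s_r^2$ as $\tau_re_r$, with $\tau_r>0$ and $\|e_r\|=1$. Angles $\psi_r$ are defined by
$$He_j=s_je^{-i\psi_j}e_j,\qquad \Ht e_l=s_le^{-i\psi_l}e_l .$$
The set $\Mc_N$ is open in the complex manifold of fractions $\mathsf A/\mathsf D$, where $\mathsf A,\mathsf D$ are coprime, $\deg\mathsf A<N=\deg\mathsf D$, $\mathsf D(0)=1$, and $\mathsf D$ has no zero in the closed disc. The range of $H$ consists of the fractions with denominator $\mathsf D$ and numerator of degree less than $N$. We rely on the following result, stated with our signs for the angles.

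\begin{thm}[G\'erard--Grellier \cite{GG10,GG12}]\label{GG}
The map $u\mapsto(s_r^2,\psi_r)_{r\le2N}$ is a diffeomorphism from $\Mc_N$ onto $\{s_1^2>\dots>s_{2N}^2>0\}\times(\R/2\pi\Z)^{2N}$. It sends the symplectic form $\Im\langle\cdot,\cdot\rangle$ to a constant multiple of $\sum_r(-1)^rds_r^2\wedge d\psi_r$. The cubic Szeg\H{o} equation
\begin{equation}\label{szego}
i\partial_tu=\Pi(|u|^2u)
\end{equation}
preserves $\Mc_N$, where it reads $\dot s_r=0$, $\dot\psi_r=-s_r^2$.
\end{thm}

We also need the inverse map, which is due to the same authors. Here is a derivation of the form that we use. As $\Ht^2$ is a rank one perturbation of $H^2$,
\begin{equation}\label{R}
R(\lambda):=\frac{\prod_l(\lambda-s_l^2)}{\prod_j(\lambda-s_j^2)}=1+\sum_j\frac{\tau_j^2}{\lambda-s_j^2},
\qquad \frac1{R(\lambda)}=1-\sum_l\frac{\tau_l^2}{\lambda-s_l^2}.
\end{equation}
So the $\tau_r$ are functions of the $s_r$. Both $(e_j)$ and $(e_l)$ are orthonormal bases of $\Ran H$. Computing $\langle(H^2-\Ht^2)e_j,e_l\rangle$ gives the first formula below, and the second is a definition:
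$$O_{jl}:=\langle e_j,e_l\rangle=\frac{\tau_j\tau_l}{s_j^2-s_l^2},\qquad U_{jl}:=\frac{s_l}{s_j}O_{jl}.$$
From $\tau_j=\langle He_j,1\rangle$ and $S^*He_j=\Ht e_j$ we get
\begin{equation}\label{rec}
\hat e_j(0)=\frac{\tau_j}{s_j}e^{i\psi_j},\qquad
S^*e_j=e^{i\psi_j}\sum_{l,j'}U_{jl}e^{-i\psi_l}O_{j'l}\,e_{j'} .
\end{equation}
A \emph{chain of order $k$} is a sequence $\br=(r_0,\dots,r_{2k})$ of positive integers which are alternately odd and even, starting with an odd one. Put $\psi_\br=\sum_p(-1)^p\psi_{r_p}$. Iterating \eqref{rec} yields $u_k=\sum_\br A^{(N)}_\br e^{i\psi_\br}$, where the entries of $\br$ are at most $2N$ and
\begin{equation}\label{chain}
A^{(N)}_\br=\tau_{r_0}\prod_{p=1}^k\big(U_{r_{2p-2}r_{2p-1}}O_{r_{2p}r_{2p-1}}\big)\frac{\tau_{r_{2k}}}{s_{r_{2k}}}
=\frac{(-1)^k\prod_{p=0}^{2k}a^{(N)}_{r_p}}{\prod_{p=1}^{2k}(s^2_{r_{p-1}}-s^2_{r_p})} .
\end{equation}
Here $a_j^{(N)}=\tau_j^2/s_j$ and $a_l^{(N)}=\tau_l^2s_l$.

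\subsection{An ensemble of rational functions}
Let $\nu_N$ be the probability measure on $\Mc_N$ with density proportional to $e^{-\Ec}$ with respect to the Liouville volume. In terms of the gaps $\delta_r=s_r^2-s_{r+1}^2$, one has $\Ec=\sum_r\lceil r/2\rceil\delta_r$. By Theorem \ref{GG}, under $\nu_N$:
\begin{equation}\label{law}
\begin{gathered}
\text{all the $\delta_r$ and $\psi_r$ are independent, $\psi_r$ is uniform,}\\
\text{and $\delta_r$ is exponential with mean $1/\lceil r/2\rceil$.}
\end{gathered}
\end{equation}
These laws do not involve $N$. We therefore fix two infinite sequences satisfying \eqref{law}, and let $u^{(N)}\in\Mc_N$ be the function built from their first $2N$ terms.

This construction is modelled on the work of Chhaibi and Najnudel \cite{CN19}. They take the independent Verblunsky coefficients of Killip and Nenciu \cite{KN04}, ordered so that their laws do not depend on the dimension. They then show that the associated rational Bernstein--Szeg\H{o} weights converge to the normalized multiplicative chaos of a log-correlated Gaussian field. Their theorem suggests the following.

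\begin{question}\label{q1}
Does $u^{(N)}$ converge as $N\to\infty$, and is the limit Gaussian?
\end{question}

\subsection{The Szeg\H{o} equation with log-correlated data}
Let $\mu$ be the law of
$$u(z)=\sum_{n\ge0}\frac{g_n}{\sqrt{n+1}}\,z^n,$$
where the $g_n$ are independent standard complex Gaussians. Up to a factor $z$, this is the holomorphic field of \cite{CN19}. Formally $d\mu\propto e^{-\Ec}du$, and \eqref{szego} conserves $\Ec$. However, $u$ belongs to $H^{-s}$ for every $s>0$ and not to $L^2$, so the nonlinearity must be renormalized. For $k<K$, set
$$\Nc_{k,K}=\sum_{\substack{n_1-n_2+n_3=k\\0\le n_1,n_2,n_3<K}}u_{n_1}\bar u_{n_2}u_{n_3}-2h_Ku_k .$$
This is a Wick polynomial, and it converges in $L^2(\mu)$ to a limit $\Nc_k$ as $K\to\infty$ (see Section \ref{sec:gauss}). The Wick-ordered equation is
\begin{equation}\label{wick}
v_k(t)=v_k(0)-i\int_0^t\Nc_k(v(s))\,ds,\qquad k\ge0,\ t\in\R .
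\end{equation}
A \emph{solution} will mean a process $v$ with continuous coordinates, on any probability space, which satisfies \eqref{wick} and is such that the law of $v(t)$ is at most $C_T\mu$ for $|t|\le T$, for every $T$. Let us review what is known.
\begin{itemize}
\item Equation \eqref{szego} is globally well-posed in $H^{1/2}_+$ \cite{GG10}. G\'erard and Pushnitski \cite{GP23} extended its flow continuously to $L^2_+$. This space has $\mu$-measure zero.
\item The equation has no dispersion, and Oh \cite{Oh11} showed that randomizing the data produces no nonlinear smoothing. For smoother Gaussian data, Coe and Tolomeo \cite{CT24} located the threshold for quasi-invariance.
\item For $\mu$ itself, Burq, Thomann and Tzvetkov \cite{BTT18} used the compactness method of Albeverio and Cruzeiro \cite{AC90}. It produces a solution with law $\mu$ at every time, as a limit in law of a subsequence of Galerkin approximations.
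\end{itemize}
To our knowledge, the question left by this last result has remained open.

\begin{question}\label{q2}
Is a solution determined by its initial datum? Do the Galerkin approximations converge to a flow?
\end{question}

\section{Main result and consequences}

Both questions have a positive answer, and the first one is the key to the second. Define
$$x_r=\sum_{i\ge1}(\delta_i-\E\delta_i)-\sum_{i<r}\delta_i,\qquad \omega_\br=\sum_p(-1)^px_{r_p}.$$
The first series converges almost surely, and $x_r$ is the limit of $s_r^2-2h_N$ as $N\to\infty$.

\begin{thm}[Main Theorem]\label{main}
\leavevmode
\begin{enumerate}
\item Almost surely, the limits $a_r=\lim_Na_r^{(N)}$ exist in $(0,\infty)$. For all $k$ and $t$, the series over chains of order $k$
\begin{equation}\label{series}
u_k(t)=\sum_\br A_\br\,e^{i\psi_\br-i\omega_\br t},\qquad
A_\br=\frac{(-1)^k\prod_{p=0}^{2k}a_{r_p}}{\prod_{p=1}^{2k}(x_{r_{p-1}}-x_{r_p})},
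\end{equation}
converges in probability when its terms are ordered by $\max\br$. For every $t$, the law of $u(t)$ is $\mu$, and the process $u$ has a version which is a solution of \eqref{wick}.
\item There is a Borel map $\Phi=(\Phi_t)_{t\in\R}$ from $\C^\N$ to $C(\R,\C^\N)$ such that every solution of \eqref{wick} satisfies $v(t)=\Phi_t(v(0))$ for all $t$, almost surely. The functions $t\mapsto v_k(t)$ are almost surely real analytic. Each $\Phi_t$ preserves $\mu$, and $\Phi_{t+s}=\Phi_t\circ\Phi_s$ holds $\mu$-almost everywhere.
\end{enumerate}
\end{thm}

\begin{proof}[Outline of the proof]
Let $u^{(N)}(t)$ be $e^{2ih_Nt}$ times the smooth solution of \eqref{szego} started from $u^{(N)}$. The first part says that evolving in time commutes with letting $N\to\infty$:
$$
\begin{array}{ccc}
u^{(N)}\sim\nu_N&\xrightarrow{\quad N\to\infty\quad}&u(0)\sim\mu\\[2pt]
\Big\downarrow{\scriptstyle\eqref{szego}}&&\Big\downarrow{\scriptstyle\eqref{wick}}\\[6pt]
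u^{(N)}(t)\sim\nu_N&\xrightarrow{\quad N\to\infty\quad}&u(t)\sim\mu .
\end{array}
$$
Next, along any solution, $\partial_t^mv_k(t)=F_{k,m}(v(t))$ for a polynomial $F_{k,m}$ which does not depend on the solution. The norm of $F_{k,m}$ can therefore be estimated on the explicit solution \eqref{series}, where independence gives the bound $C^{m+1}m!$. This forces every solution to be analytic in time, and hence determined by its initial datum.
\end{proof}

We state the consequences before turning to the details. Their proofs use the elementary facts of Section \ref{sec:gauss}.

\subsection{Convergence of the Galerkin approximations}
Let $v^K$ solve $i\partial_tv^K_k=\Nc_{k,K}(v^K)$ for $k<K$, the other modes being constant. This Hamiltonian system conserves $\sum_{k<K}(k+1)|v_k^K|^2$. It is thus global and preserves $\mu$.

\begin{corollary}
Let all the $v^K$ start from the same datum $u$ of law $\mu$. For all $s,T>0$, the sequence $v^K$ converges in probability to $\Phi(u)$ in $C([-T,T],H^{-s})$.
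\end{corollary}
\begin{proof}
Since $\E|\partial_tv_k^K|^2\le\|\Nc_k\|_{L^2(\mu)}^2$, the laws of the $v^K$ are tight on $C(\R,\C^\N)$. For $k<K_0<K$,
$$\E\Big|v^K_k(t)-v_k^K(0)+i\int_0^t\Nc_{k,K_0}(v^K(s))\,ds\Big|\le|t|\,\|\Nc_k-\Nc_{k,K_0}\|_{L^2(\mu)} .$$
So every limit point is a solution. By Theorem \ref{main}, $(u,v^K)$ converges in law to $(u,\Phi(u))$. Approximating $\Phi$ in $\mu$-probability by continuous maps shows that $v^K\to\Phi(u)$ in probability in $C(\R,\C^\N)$. Finally, the bound $\sup_{|t|\le T}|v_k|^2\le|v_k(0)|^2+2\int_{-T}^T|v_k||\dot v_k|$ and \eqref{normN} give $\E\sup_{|t|\le T}|v_k^K|^2\le C_T\,c_k\log(k+2)$. This controls the tails in $H^{-s}$.
\end{proof}

\subsection{Renormalizing by the mass}
One may subtract the truncated mass $2\sum_{n<K}|u_n|^2$ instead of $2h_K$, as is done in \cite{BTT18}. The nonlinearity is then $\Nc_k-2X_0u_k$, where $X_0=\sum_n(|u_n|^2-c_n)$.

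\begin{corollary}
The solutions of this equation are exactly the processes of the form $v(t)=e^{2itX_0(v(0))}\Phi_t(v(0))$ whose initial law is at most a multiple of $\mu$.
\end{corollary}
\begin{proof}
With the notation of Section \ref{sec:gauss}, the derivative of $\E_KX_0$ along a solution of either equation is $\Lc\E_KX_0$. We have $X_0\in\Dc$, so this converges to $\Lc X_0$ along powers of $2$. The Galerkin system conserves the truncated mass, so $\E_K\Lc\E_KX_0=0$, and therefore $\Lc X_0=0$. Thus both equations conserve $X_0$. The map $u\mapsto e^{2itX_0(u)}u$ preserves $\mu$, and it turns the solutions of one equation into those of the other.
\end{proof}

\subsection{An identity in law}
For $k=0$, the Main Theorem says that
$$u_0(t)=\sum_{j\text{ odd}}a_je^{i\psi_j-ix_jt}$$
is a standard complex Gaussian at each time. This is a counterpart of the series expressing a Gaussian variable through Verblunsky coefficients in \cite{CN19}. The largest frequency $x_1$ is a sum of two independent centred Gumbel variables, because the odd gaps and the even gaps each contribute one.

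\subsection{Further remarks}
\emph{On the ingredients.} From \cite{CN19} we take the idea of realizing the Gaussian field as the limit of a consistent family with independent spectral coordinates. We do not use their theorem, and we identify the limit by another method. That method is the classical Kubo--Martin--Schwinger identity, for which we refer to \cite{AS23}. The uniqueness argument is a pathwise form of Nelson's method of analytic vectors \cite{Nel59}.

\emph{On other integrable equations.} Tzvetkov \cite{Tz23} built invariant measures for the Benjamin--Ono equation as product measures in Birkhoff coordinates, and asked how they compare with Gaussian measures. Flows for white noise data are constructed in \cite{KMV20} for KdV on the line, and announced in \cite{NLS26} for the cubic Schr\"odinger equation on the circle. These equations are dispersive.

\emph{On what is not proved.} Uniqueness holds among processes whose laws are dominated by $\mu$, and we say nothing about individual deterministic trajectories. We prove convergence for the Galerkin approximations and for the rational solutions $u^{(N)}(t)$ of \eqref{szego}. We do not treat solutions of \eqref{szego} with mollified data, whose laws are not invariant.

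\subsection{Structure of the paper}
Section \ref{sec:gauss} constructs the polynomials $F_{k,m}$. Section \ref{sec:begin} proves the Main Theorem, assuming Lemmas \ref{A} and \ref{B}. Section \ref{sec:est} contains the estimates on the spectral data and the proof of Lemma \ref{A}. Section \ref{sec:end} proves Lemma \ref{B}.

\section{The Liouville operator on the Gaussian space}\label{sec:gauss}

We use standard facts on Wiener chaos and hypercontractivity \cite{Jan97}. Write $\|\cdot\|_\mu$ for the norm of $L^2(\mu)$, and $\E_K$ for conditional expectation given $u_0,\dots,u_{K-1}$. A function has \emph{charge} $\kappa$ if it is multiplied by $e^{i\kappa t}$ when each $u_n$ is replaced by $e^{i(n+1)t}u_n$. Functions of different charges are orthogonal.

Let $X_q=\sum_n{:}u_{n+q}\bar u_n{:}$ for $q\in\Z$, and $Y_q=\sum_{n=0}^qu_nu_{q-n}$ for $q\ge0$. Modes with a negative index are zero. For $q\ge0$,
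$$\|X_q\|_\mu^2=\sum_{n\ge1}\frac1{n(n+q)},\qquad\|Y_q\|_\mu^2=\frac{4h_{q+1}}{q+2},$$
and the first sum is $h_q/q$ when $q\ge1$.

The variable $\Nc_k=\sum_{n_1-n_2+n_3=k}{:}u_{n_1}\bar u_{n_2}u_{n_3}{:}$ lies in the third chaos and has charge $k+1$. It satisfies $\E_K\Nc_k=\Nc_{k,K}$ and $\|\Nc_k\|_\mu^2=\sum_{q\ge k}c_{q-k}\|Y_q\|_\mu^2$. The terms missing from $\Nc_{k,K}$ all have $q=n_1+n_3\ge K$, so
\begin{equation}\label{tailN}
\|\Nc_k-\Nc_{k,K}\|_\mu\ll K^{-1/3}\qquad\text{uniformly in }k\le K/2 .
\end{equation}
By partial fractions,
$$(k+1)\|\Nc_k\|_\mu^2=4\sum_{n>k}h_n\Big(\frac1{n-k}-\frac1{n+1}\Big)
=4\sum_{n\ge1}\frac{h_{n+k}-h_{n-1}}n+4\sum_{n=2}^{k+1}\frac{h_{n-1}}n .$$
That is, with an absolute implicit constant,
\begin{equation}\label{normN}
(k+1)\|\Nc_k\|_\mu^2=4\sum_{q=0}^k\|X_q\|_\mu^2+\sum_{q<k}\|Y_q\|_\mu^2\ll\log^2(k+2).
\end{equation}
We also record that
\begin{equation}\label{deriv}
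\partial_n\Nc_k=2X_{k-n},\quad\bar\partial_n\Nc_k=Y_{k+n},\quad\partial_nX_q=\bar u_{n-q},\quad\bar\partial_nX_q=u_{n+q}.
\end{equation}

Let $\Pc_{d,K}$ be the space of polynomials of degree at most $d$ in the $u_n,\bar u_n$ with $n<K$, and let $\Pc$ be the union of these spaces. For $F\in\Pc$, put
$$\Lc F=-i\sum_n\big(\Nc_n\,\partial_nF-\overline{\Nc_n}\,\bar\partial_nF\big).$$
For large $K$, $\E_K\Lc F$ is the derivative of $F$ along the Galerkin flow, so $\Lc F$ has mean zero. As $\Lc$ is a derivation which commutes with conjugation, it is skew-symmetric on $\Pc$.

\begin{lemma}\label{Lbound}
For $F\in\Pc_{d,K}$ and $K'\ge2K$,
$$\|\Lc F\|_\mu\ll\log(K+2)\|F\|_\mu,\qquad\|(1-\E_{K'})\Lc F\|_\mu\ll K^{3/2}K'^{-1/3}\|F\|_\mu .$$
\end{lemma}
\begin{proof}
The second bound follows from \eqref{tailN}, hypercontractivity, and the inequality $\|\partial_nF\|_\mu+\|\bar\partial_nF\|_\mu\ll\sqrt K\|F\|_\mu$ for $n<K$.

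For the first, the product formula gives $\Lc=\Lc_2+\Lc_0+\Lc_{-2}+\Lc_{-4}$, where $\Lc_{2-2p}$ contains $p$ contractions and raises the order of the chaos by $2-2p$. Identify each chaos with a space of symmetric tensors. Up to constants depending on $d$, the operator $\Lc_2$ applies its restriction to the first chaos to one factor and then symmetrizes. Likewise, $\Lc_0$ applies its restriction to the second chaos to two factors. So it is enough to bound these two restrictions.

The first one sends $u_n$ to $-i\Nc_n$ and $\bar u_n$ to $i\overline{\Nc_n}$. These images are orthogonal, so \eqref{normN} bounds its norm by $C\log(K+2)$. For the second one, \eqref{deriv} gives
$$\Lc_0({:}u_n\bar u_{n'}{:})=-2i(c_{n'}-c_n)X_{n-n'},\qquad\Lc_0(u_nu_{n'})=-i(c_n+c_{n'})Y_{n+n'} .$$
We have $c_{n'}-c_n=(n-n')c_nc_{n'}$ and $c_n+c_{n'}=(n+n'+2)c_nc_{n'}$. Hence, on the second chaos,
$$\Lc_0=-2i\sum_{q\in\Z}q\,\langle\cdot,X_q\rangle_\mu X_q-\frac i2\sum_{q\ge0}(q+2)\big(\langle\cdot,Y_q\rangle_\mu Y_q-\langle\cdot,\bar Y_q\rangle_\mu\bar Y_q\big).$$
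The vectors appearing here are orthogonal, and only $|q|<2K$ contributes. So the norm is at most $2h_{2K}$.

Finally, skew-symmetry gives $\Lc_{-4}=0$ and $\|\Lc_{-2}F\|_\mu^2=-\langle F,\Lc_2\Lc_{-2}F\rangle_\mu$. Since $\Lc_{-2}F\in\Pc_{d,2K}$, the bound for $\Lc_2$ implies the one for $\Lc_{-2}$.
\end{proof}

Let $\Dc$ be the space of $F\in L^2(\mu)$ with a finite chaos expansion such that $\|F-\E_KF\|_\mu=O(K^{-\eps})$ for some $\eps>0$. For such an $F$, write $F=\E_1F+\sum_{i\ge1}(\E_{2^i}-\E_{2^{i-1}})F$. By the first bound of Lemma \ref{Lbound}, $\Lc F:=\lim_i\Lc\E_{2^i}F$ exists in $L^2(\mu)$. To estimate $(1-\E_{K'})\Lc F$, apply the second bound to the terms with $2^i\le K'^{1/10}$ and the first bound to the others. This shows that $\Lc F\in\Dc$. We may thus define
$$F_{k,m}=\Lc^mu_k\in\Dc,$$
which has degree at most $2m+1$.

\begin{proposition}\label{smooth}
If $v$ is a solution, then each $v_k$ is almost surely smooth. For all $m$ and $t$, $\partial_t^mv_k(t)=F_{k,m}(v(t))$ almost surely.
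\end{proposition}
\begin{proof}
For $F\in\Pc$, the chain rule gives $F(v(t))=F(v(0))+\int_0^t\Lc F(v(s))\,ds$. The laws of the $v(s)$ are dominated by $\mu$, so this identity extends to $F\in\Dc$, almost surely for each $t$. Applied to $F_{k,m}$, it provides a continuous version $V_m$ of $F_{k,m}(v(\cdot))$. By Fubini's theorem $V_m'=V_{m+1}$, and $V_0=v_k$.
\end{proof}

\section{First part of the proof of the Main Theorem}\label{sec:begin}

In this section we prove Theorem \ref{main} from two lemmas, which are stated where they are used and proved later. Set $\omega_\br^{(N)}=\sum_p(-1)^p(s_{r_p}^2-2h_N)$. By Theorem \ref{GG},
$$u_k^{(N)}(t)=\sum_\br A_\br^{(N)}e^{i\psi_\br-i\omega_\br^{(N)}t},$$
and $u^{(N)}(t)$ has law $\nu_N$ at every time. Moreover
\begin{equation}\label{eqN}
i\partial_tu_k^{(N)}=\Nc_k^{(N)}(u^{(N)}),\qquad\Nc_k^{(N)}(u):=\widehat{|u|^2u}(k)-2h_Nu_k .
\end{equation}
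Let $\E_\psi$ denote expectation over the angles only. The monomial $e^{i\psi_\br}$ determines the odd entries and the even entries of $\br$ up to their order. So, for coefficients $b_\br$ which depend only on the gaps,
\begin{equation}\label{orth}
\E_\psi\Big|\sum_\br b_\br e^{i\psi_\br}\Big|^2\le k!\,(k+1)!\sum_\br|b_\br|^2 .
\end{equation}

\subsection*{Convergence}
Fix $r$ and an odd index $j_0>r$. For $i>r$, put $t_i=x_r-x_i$, so that $t_{2N+1}=s_r^2\to\infty$. By \eqref{R}, for large $N$, $\tau_r^2$ is a positive factor independent of $N$ times
$$\Big(\prod_{j_0\le j<2N}\frac{t_{j+1}}{t_j}\Big)^{\pm1},$$
with the sign $+$ for odd $r$ and $-$ for even $r$. Let $E'$ be the union of the intervals $[t_j,t_{j+1}]$, $j\ge j_0$. The logarithm of the product is
$$\frac12\log\frac{s_r^2}{t_{j_0}}+\int_{t_{j_0}}^{t_{2N+1}}\Big(\mathbf 1_{E'}(t)-\frac12\Big)\frac{dt}t .$$
The series $\sum(-1)^i\delta_i$ converges almost surely, so the integral converges by Dirichlet's test. Hence $a_r^{(N)}$ has a positive limit, and $A_\br^{(N)}\to A_\br$ for every chain. The following lemma controls the tails.

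\begin{lemma}\label{A}
There are random variables $\Xi_N\ge2$, which are functions of the gaps and satisfy $\sup_N\E\,\Xi_N^{1/4}<\infty$, such that for chains of order $k$,
$$\sum_\br\big(A_\br^{(N)}\big)^2(\max\br)^\eps\,e^{\eps|\omega_\br^{(N)}|}\le\Xi_N^C .$$
\end{lemma}

By Fatou's lemma, the same bound holds for $A_\br$ and $\omega_\br$, with $\Xi_\infty=\liminf\Xi_N$ and $\E\,\Xi_\infty^{1/4}<\infty$. By \eqref{orth}, the chains with $\max\br\ge J$ contribute at most $\Xi_N^CJ^{-\eps}$ to the conditional second moment, for $N\le\infty$. Therefore \eqref{series} converges, and $u_k^{(N)}(t)\to u_k(t)$ in probability.

\subsection*{Identification of the limit}
The second lemma is the following.

\begin{lemma}\label{B}
For every $F\in\Pc$, we have $\int F\,d\nu_N\to\int F\,d\mu$. For $k<K$,
$$\int\big|\Nc_k^{(N)}-\Nc_{k,K}\big|^2d\nu_N\longrightarrow\|\Nc_k-\Nc_{k,K}\|_\mu^2 .$$
\end{lemma}

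By the first statement, $u(t)$ has law $\mu$, and $u_k^{(N)}(t)\to u_k(t)$ in every $L^p(\P)$, $p<\infty$. The moments are bounded uniformly in $t$, so the convergence also holds in $L^p([-T,T]\times\Omega)$ for a measurable version of $u$. Integrate \eqref{eqN} in time and let $N\to\infty$. The second statement gives
$$\E\Big|u_k(t)-u_k(0)+i\int_0^t\Nc_{k,K}(u(s))\,ds\Big|\le|t|\,\|\Nc_k-\Nc_{k,K}\|_\mu .$$
Letting $K\to\infty$ proves \eqref{wick} for each $t$. The right-hand side of \eqref{wick} then provides a continuous version. This proves part (1).

\subsection*{Analyticity and uniqueness}
By \eqref{orth}, the $m$-th difference quotients of \eqref{series} at time $0$ have a conditional second moment at most $C\sum_\br A_\br^2\omega_\br^{2m}$. By Proposition \ref{smooth}, they converge almost surely to $F_{k,m}(u(0))$. Fatou's lemma and Lemma \ref{A} give
$$\E_\psi|F_{k,m}(u(0))|^2\le\eps^{-2m}(2m)!\;\Xi_\infty^C .$$
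So there is $p\in(0,1)$, depending only on $k$, such that $\|F_{k,m}\|_{L^p(\mu)}\le C^{m+1}m!$. A polynomial $F$ of degree $d$ satisfies $\|F\|_{L^4}\le3^{d/2}\|F\|_{L^2}$, and H\"older's inequality turns this into $\|F\|_{L^2}\le C_p^d\|F\|_{L^p}$. Since $d\le2m+1$, we obtain
\begin{equation}\label{analytic}
\|F_{k,m}\|_\mu\le C^{m+1}m!\,.
\end{equation}

Now let $v$ be any solution. By Proposition \ref{smooth},
$$\sup_{|t|\le T}|\partial_t^mv_k(t)|\le|F_{k,m}(v(0))|+\int_{-T}^T|F_{k,m+1}(v(s))|\,ds .$$
With \eqref{analytic}, this gives a deterministic $\rho_k>0$ such that, for every $T$,
$$\E\sum_m\frac{\rho_k^m}{m!}\sup_{|t|\le T}|\partial_t^mv_k(t)|<\infty .$$
Thus, almost surely, $v_k$ agrees with its Taylor series within distance $\rho_k$ of every point. It is recovered from the numbers $F_{k,m}(v(0))$, $m\ge0$, by successive re-expansions with step $\rho_k/2$. This procedure defines a Borel map $\Phi$, which does not depend on $v$. We set $\Phi=0$ on the null set where it fails.

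Applying this to the solution \eqref{series} shows that $\Phi_t$ preserves $\mu$ and that $\Phi(u)$ is a solution when $u$ has law $\mu$. Then $t\mapsto\Phi_{t+s}(u)$ is a solution started from $\Phi_s(u)$, which gives the group law. This proves part (2).

\section{Estimates on the spectral data}\label{sec:est}

In this section $N$ is fixed. We write $h=h_N$ and $\Xi=\Xi_N$.

\subsection{The gaps}
Let $r_*\le2N+1$ be the smallest positive integer such that, for $r_*\le r\le2N$ and for both signs,
$$\Big|\sum_{i=r}^{2N}(\pm1)^i(\delta_i-\E\delta_i)\Big|\le r^{-1/3}.$$
We have $\E e^{\theta(\delta_i-\E\delta_i)}\le e^{4\theta^2/i^2}$ for $|\theta|\le i/4$. Taking $|\theta|=\sqrt r/4$, the condition fails at $r$ with probability $O(e^{-r^{1/6}/4})$. Define
$$\Xi=2+r_*+e^{|s_1^2-2h|}.$$
Then $\E\,\Xi^{1/4}$ is bounded uniformly in $N$. For $r\ge r_*$, we have $s_r^2=2h-2\log r+O(1)$. By monotonicity it follows that
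\begin{equation}\label{loc}
|s_r^2-2h+2\log r|\le C\log\Xi\qquad(1\le r\le2N+1).
\end{equation}

\subsection{The spectral weights}
Put $w_j=\tau_j^2/s_j^2$ and $w_0=R(0)=1-\sum_jw_j$. By \eqref{R},
$$\frac{R(\lambda)}\lambda=\frac{w_0}\lambda+\sum_j\frac{w_j}{\lambda-s_j^2}.$$

\begin{proposition}\label{weights}
For all $j$, $l$ and $J\ge1$,
$$s_1w_j\le\Xi^Cj^{-1/6},\quad s_1w_0\le\Xi^CN^{-1/6},\quad s_1\tau_l^2\le\Xi^Cl^{-1/7},\quad\sum_{j\ge J}(s_1w_j)^2\le\Xi^CJ^{-1/7}.$$
\end{proposition}
\begin{proof}
Let $E=\bigcup_j[s_{j+1}^2,s_j^2]$. Then
$$R(\lambda)=\Big(\frac\lambda{\lambda-s_1^2}\Big)^{1/2}e^{I(\lambda)},\qquad I(\lambda)=\int_0^{s_1^2}\frac{\mathbf 1_E(t)-\frac12}{\lambda-t}\,dt .$$
Let $\eta_r=r^{-1/3}$ and $\lambda_r=s_r^2+i\eta_r$, for $1\le r\le2N+1$. We claim that $|I(\lambda)|\le C\log\Xi$ at each $\lambda_r$, and also at $\lambda=s_1^2+1$. Split the integral at $t_*=s_{r_*}^2$.

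The primitive $\Delta(t)=\int_0^t(\mathbf 1_E-\frac12)$ is affine between consecutive points $s_r^2$, and $\Delta(s_r^2)=\frac12\sum_{i=r}^{2N}(-1)^{i-1}\delta_i$. This is $O(r^{-1/3})$ for $r\ge r_*$. Hence $|\Delta(t)|\ll e^{(t-2h)/6}\ll r_*^{-1/3}$ on $[0,t_*]$. On this interval we therefore have $|\Delta|\ll1$ everywhere, and $|\Delta(t)|\ll\eta_r$ when $|t-s_r^2|\le1$, whether $r\ge r_*$ or $r<r_*$. An integration by parts shows that $[0,t_*]$ contributes $O(1)$.

The interval $[t_*,s_1^2]$ has length $O(\log\Xi)$. Its distance to $\lambda_r$ is at least $\eta_r$, and it is at least $1$ when $r/r_*$ exceeds a constant. In all cases the distance is at least $1/(C\Xi)$, so this interval contributes $O(\log\Xi)$. The same two arguments apply at $s_1^2+1$, and the claim follows.

Taking imaginary parts gives $w_j\le\eta_j|R(\lambda_j)/\lambda_j|$ and $\tau_l^2\le\eta_l/|R(\lambda_l)|$. Similarly, $w_0\le\eta_{2N+1}|R(\lambda_{2N+1})/\lambda_{2N+1}|$. We also have
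$$|\lambda_r|\,|\lambda_r-s_1^2|\ge\eta_rs_1^2/2,\qquad|\lambda_l-s_1^2|\ll\log\Xi+\log l,$$
the latter by \eqref{loc}. The first three bounds follow. At $\lambda=s_1^2+1$ we get $\sum_js_1w_j/(1+s_1^2-s_j^2)\le\Xi^C$, hence $\sum_js_1w_j/\log(j+1)\le\Xi^C$. Combined with the first bound, this gives the fourth.
\end{proof}

\subsection{Propagation along chains}
Define a symmetric matrix $M$ indexed by $\{1,\dots,2N\}$ by $M_{jl}=M_{lj}=\max(O_{jl}^2,U_{jl}^2)$, with zero entries between indices of equal parity. The matrix $O$ is orthogonal. Since $\Ht^2\le H^2$ on $\Ran H$, where both are invertible,
$$\sum_lU_{jl}^2=s_j^{-2}\langle\Ht^2e_j,e_j\rangle\le1,\qquad\sum_jU_{jl}^2=s_l^2\langle(H^2)^{-1}e_l,e_l\rangle\le1 .$$
So the rows of $M$ have sums at most $2$, and $M$ has norm at most $2$ on $\ell^2$. Define a vector $W$ by $W_j=s_1w_j$ and $W_l=0$.

\begin{proposition}\label{prop}
For every $p\ge0$ and $J\ge1$, $\ \|\mathbf 1_{\ge J}M^pW\|_{\ell^2}\le\Xi^CJ^{-\eps}$.
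\end{proposition}
\begin{proof}
For $p=0$ this is contained in Proposition \ref{weights}. In particular $\|M^pW\|_{\ell^2}\le\Xi^C$, so we may assume that $J$ exceeds any fixed power of $\Xi$. Let $J'=J^{1/14}$. By \eqref{loc}, $s_{r'}^2-s_r^2\ge1$ whenever $r'<J'$ and $r\ge J$. Since
$$M_{jl}\le\frac{(s_1w_j)(s_1\tau_l^2)}{(s_j^2-s_l^2)^2},$$
we get $M_{rr'}\le\Xi^CJ^{-1/7}$ for such indices. By Schur's test, $\mathbf 1_{\ge J}M\mathbf 1_{<J'}$ has norm at most $(2J'\,\Xi^CJ^{-1/7})^{1/2}\le\Xi^CJ^{-1/28}$. Therefore
$$\|\mathbf 1_{\ge J}M^{p+1}W\|_{\ell^2}\le2\|\mathbf 1_{\ge J'}M^pW\|_{\ell^2}+\Xi^CJ^{-1/28},$$
and we conclude by induction on $p$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{A}]
By \eqref{chain}, $(A_\br^{(N)})^2\le W_{r_0}M_{r_0r_1}\cdots M_{r_{2k-1}r_{2k}}W_{r_{2k}}$. Summing over the position of an entry which is at least $J$,
$$\sum_{\max\br\ge J}\big(A_\br^{(N)}\big)^2\le\sum_{p=0}^{2k}\|\mathbf 1_{\ge J}M^pW\|_{\ell^2}\|M^{2k-p}W\|_{\ell^2}\le\Xi^CJ^{-\eps}.$$
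By \eqref{loc}, $|\omega_\br^{(N)}|\ll\log\Xi+\log\max\br$. Summing over dyadic values of $J$ proves the lemma, with a smaller $\eps$.
\end{proof}

\subsection{The range of the Hankel operator}
Let $B=z^N\overline{\mathsf D(1/\bar z)}/\mathsf D$. This is a Blaschke product, with $\ker H=BL^2_+$ and $\Ran H=(BL^2_+)^\perp$. The distance $\beta_k$ from $z^k$ to $\Ran H$ satisfies
$$\beta_k^2=\sum_{n\le k}|\hat B(n)|^2\le1 .$$

\begin{proposition}\label{range}
For every $k$, $\ \E\beta_k^2\ll N^{-\eps}$.
\end{proposition}
\begin{proof}
It is enough to show that $\E_\psi|\hat B(k)|^2\le\Xi^CN^{-\eps}$ for every $k$. Indeed, this quantity is at most $1$, so it is bounded by its small powers, and $\E\,\Xi^{1/4}$ is bounded. We may assume that $N$ exceeds a large power of $\Xi$. Then \eqref{loc} gives $s_r\ge1$ for $r\le\sqrt N$.

First, $|B(0)|^2=\beta_0^2=w_0\le\Xi^CN^{-1/6}$. Next, $0=HB=\overline{B(0)}u+\Ht(S^*B)$ and $S^*B\in\Ran H$. Hence
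$$S^*B=-B(0)\sum_l\frac{\tau_l}{s_l}e^{-i\psi_l}e_l .$$
The numbers $y_l=w_0\tau_l^2/s_l^2$ add up to $\|S^*B\|^2\le1$. Write $e_l=\sum_jO_{jl}e_j$, expand $\hat e_j(k)$ by \eqref{rec}, and argue as for \eqref{orth}. This gives
$$\E_\psi|\hat B(k+1)|^2\ll s_1^{-1}\sum_ly_l\,(M^{2k+1}W)_l .$$
The indices $l>\sqrt N$ contribute at most $\Xi^CN^{-\eps}$, by Proposition \ref{prop}. For the others we use
$$s_1^{-1}\sum_{l\le\sqrt N}y_l\le s_1^{-1}w_0\|u\|^2\le s_1w_0\le\Xi^CN^{-1/6}.\qedhere$$
\end{proof}

\section{End of the proof of the Main Theorem}\label{sec:end}

It remains to prove Lemma \ref{B}. From now on $\E$ denotes expectation under $\nu_N$. On $\Mc_N$, put
$$X_q^{(N)}=\widehat{|u|^2}(q)-h_N\mathbf 1_{q=0}.$$
The relations \eqref{deriv} hold for $X_q^{(N)}$ and $\Nc_k^{(N)}$, and these functions have the same charges as $X_q$ and $\Nc_k$. Write $\grad F=\sum_n(\bar\partial_nF)z^n$. For $q\ge1$,
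\begin{equation}\label{grads}
\begin{aligned}
\grad X_q^{(N)}&=S^{*q}u,&\qquad\grad\,\overline{X_q^{(N)}}&=z^qu,\\
\grad\Nc_k^{(N)}&=S^{*k}(u^2),&\qquad\grad\,\overline{\Nc_k^{(N)}}&=2\Pi\big(z^k(|u|^2-h_N)\big).
\end{aligned}
\end{equation}
Call $F$ \emph{tame} if it is a fixed polynomial in finitely many of the $u_n$, $X_q^{(N)}$, $\Nc_k^{(N)}$ and their conjugates. We have $\|u\|\le s_1$ and $\|u\|_{L^4}^4\le2s_1^4$. So for a tame function, $|F|$, $\|\grad F\|$ and $\|\grad\bar F\|$ are bounded by a polynomial in $s_1^2+h_N$. All their moments are thus bounded by powers of $\log(N+1)$.

\subsection{The tangent space}
Differentiating $\mathsf A/\mathsf D$ shows that the tangent space of $\Mc_N$ at $u$ consists of the fractions with denominator $\mathsf D^2$ and numerator of degree less than $2N$. It is therefore
$$(B^2L^2_+)^\perp=\Ran H\oplus B\Ran H .$$
Let $P$ be the orthogonal projection onto it. This space is invariant under $S^*$, and it contains $u$ and $u^2$. Hence $\grad X_q^{(N)}$ and $\grad\Nc_k^{(N)}$ are tangent. Moreover,
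$$\|(1-P)z^n\|\le\beta_n,\qquad\|(1-P)z^ng\|\le\sqrt n\,\beta_n\|g\|\quad(g\in\Ran H).$$
For the second bound, note that $z^ng$ is orthogonal to $z^nBL^2_+$. So $z^ng=g'+Bf$, where $g'\in\Ran H$ and $f$ is a polynomial of degree less than $n$ with $\|f\|\le\|g\|$. The distance from $Bf$ to $B\Ran H$ is at most $\sqrt n\beta_n\|f\|$.

Now $\Pi(z^k|u|^2)$ is the sum of $z^kHu$ and of a polynomial of degree less than $k$, whose coefficients are at most $\|u\|^2$ in modulus. By Proposition \ref{range}, the logarithmic moment bounds and the Cauchy--Schwarz inequality,
\begin{equation}\label{almost}
\E\|(1-P)g\|^2\ll N^{-\eps}\qquad\text{for }g=z^n\text{ and for each vector $g$ in \eqref{grads}}.
\end{equation}

\subsection{Integration by parts}

\begin{proposition}\label{kms}
Let $F$ be tame. Let $G$ be one of the functions $u_n$, $X_q^{(N)}$ with $q\ge1$, or $\Nc_k^{(N)}$, and let $\kappa$ be its charge. Then
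$$\kappa\,\E[F\bar G]=\E\big[\langle P\grad\bar G,\grad\bar F\rangle-\langle P\grad F,\grad G\rangle\big].$$
\end{proposition}
\begin{proof}
Since $\Mc_N$ is a complex submanifold, the Hamiltonian vector field of a real function $f$ on it is $-iP\grad f$, up to a normalization which we fix in this way. The expression inside the last expectation is then $i\{F,\bar G\}$, where $\{\cdot,\cdot\}$ is the Poisson bracket. The flow $u_n\mapsto e^{-i(n+1)t}u_n$ preserves $\Mc_N$, so it is the Hamiltonian flow of $\Ec$ on $\Mc_N$. Hence $i\{\Ec,\bar G\}=\kappa\bar G$.

Let $\phi:\R_+\to[0,1]$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The function $\chi=\prod_r\phi(\delta_r/\eta)(1-\phi(\eta\delta_r))$ has compact support in $\Mc_N$. By Liouville's theorem, $\{\chi Fe^{-\Ec},\bar G\}$ has integral zero, that is,
$$\kappa\,\E[\chi F\bar G]=\E\big[\chi\,i\{F,\bar G\}\big]+\E\big[F\,i\{\chi,\bar G\}\big].$$
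We must show that the last term tends to $0$ as $\eta\to0$, with $N$ fixed.

By Theorem \ref{GG}, $\{\delta_r,\bar G\}$ is a linear combination of $\partial_{\psi_r}\bar G$ and $\partial_{\psi_{r+1}}\bar G$, the second being absent if $r=2N$. By \eqref{rec}, $G$ is a sum over chains of a fixed order. For $u_n$ this is \eqref{chain}. For $\Nc_k^{(N)}$, the amplitudes are multiplied by $\omega_\br^{(N)}$, by \eqref{eqN}. For $X_q^{(N)}=\langle S^{*q}u,u\rangle$, the last factor $\tau/s$ in \eqref{chain} is replaced by $\tau$, and the last angle is omitted. In particular $G$ is a trigonometric polynomial of bounded degree in each angle. By Bernstein's inequality, $\{\delta_r,\bar G\}$ is bounded by a polynomial in $s_1^2+h_N$.

We have $|\partial_{\delta_r}\chi|\ll\eta^{-1}\mathbf 1_{\delta_r\le2\eta}+\eta$, and $\delta_r$ has a bounded density. By dominated convergence, it suffices to check that $\{\delta_r,\bar G\}\to0$ as $\delta_r\to0$, when the angles and the other gaps are fixed.

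If $r=2N$, every chain through $2N$ contains the factor $s_{2N}$, which tends to $0$. If $r<2N$, then $\tau_r$ and $\tau_{r+1}$ tend to $0$, by \eqref{R}. So do the entries of $O$ and $U$ between an index in $\{r,r+1\}$ and an index outside this pair. A chain which visits the pair either starts in it or enters it from outside. In both cases one of its factors tends to $0$, while the others stay bounded. This proves the claim.
\end{proof}

\subsection{Proof of Lemma \ref{B}}
By \eqref{traces}, $\|u\|^2=\sum_j\delta_j$. Therefore
\begin{equation}\label{mass}
\E X_0^{(N)}=0,\qquad\E\big(X_0^{(N)}\big)^2=\sum_{n\le N}n^{-2}\longrightarrow\|X_0\|_\mu^2 .
\end{equation}
The functions $\Nc_k^{(N)}$ and $X_q^{(N)}$, $q\ne0$, also have mean zero, because their charge is not zero and the flow of $\Ec$ preserves $\nu_N$.

\emph{Mixed moments.} Proposition \ref{kms} with $G=u_n$, together with \eqref{almost}, shows that for tame $F$,
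$$(n+1)\,\E[\bar u_nF]=\E[\partial_nF]+o(1),\qquad(n+1)\,\E[u_nF]=\E[\bar\partial_nF]+o(1).$$
Under $\mu$, the same identities hold with no error term. Consider the products of an element of $\Pc$ with one of $1$, $X_q^{(N)}$, $\Nc_k^{(N)}$. By \eqref{deriv}, their linear span is stable under $\partial_n$ and $\bar\partial_n$, and each integration by parts lowers the total degree by $2$. By induction on this degree, the expectation of every such product converges to that of its Gaussian counterpart. This proves the first statement of the lemma. It also shows that
$$\E\big[\Nc_k^{(N)}\overline{\Nc_{k,K}}\big]\longrightarrow\langle\Nc_k,\Nc_{k,K}\rangle_\mu,\qquad\E|\Nc_{k,K}|^2\longrightarrow\|\Nc_{k,K}\|_\mu^2 .$$
It remains to prove that $\E|\Nc_k^{(N)}|^2\to\|\Nc_k\|_\mu^2$.

\emph{Second moments.} Take $F=G=X_q^{(N)}$ with $q\ge1$ in Proposition \ref{kms}. By \eqref{grads} and \eqref{almost},
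\begin{equation}\label{Xq}
q\,\E|X_q^{(N)}|^2=\E\big[\|z^qu\|^2-\|S^{*q}u\|^2\big]+o(1)\longrightarrow\sum_{n<q}c_n=q\|X_q\|_\mu^2 .
\end{equation}
Now take $F=G=\Nc_k^{(N)}$. We have $2\sum_{q\ge1}|X_q^{(N)}|^2=\|u\|_{L^4}^4-\|u\|^4$, so
\begin{align*}
(k+1)\,\E|\Nc_k^{(N)}|^2
&=\E\Big[4\sum_{q\ge-k}|X_q^{(N)}|^2-\sum_{q\ge k}|Y_q|^2\Big]+o(1)\\
&=\E\big[\|u\|_{L^4}^4-2\|u\|^4\big]+4\sum_{q=0}^k\E|X_q^{(N)}|^2+\sum_{q<k}\E|Y_q|^2+o(1).
\end{align*}
The first term on the last line is the only one which could retain a contribution from high frequencies, and it can be computed exactly. By \eqref{traces},
$$\|u\|_{L^4}^4=\sum_j\delta_j(\delta_j+2s_{j+1}^2)=\|u\|^4+2\sum_{j<l}\delta_j\delta_l .$$
By \eqref{law},
$$2\,\E\sum_{j<l}\delta_j\delta_l=2\sum_{n\le n'\le N}\frac1{nn'}=h_N^2+\sum_{n\le N}\frac1{n^2}=\E\|u\|^4 .$$
So this term vanishes for every $N$. By \eqref{mass}, \eqref{Xq} and the convergence of the mixed moments,
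$$(k+1)\,\E|\Nc_k^{(N)}|^2\longrightarrow4\sum_{q=0}^k\|X_q\|_\mu^2+\sum_{q<k}\|Y_q\|_\mu^2 .$$
By \eqref{normN}, this limit is $(k+1)\|\Nc_k\|_\mu^2$. Lemma \ref{B} follows, and with it the Main Theorem. \qed

\begin{thebibliography}{KMV20}

\bibitem[AC90]{AC90} S. Albeverio and A. B. Cruzeiro. Global flows with invariant (Gibbs) measures for Euler and Navier--Stokes two dimensional fluids. \emph{Comm. Math. Phys.} 129 (1990).

\bibitem[AS23]{AS23} Z. Ammari and V. Sohinger. Gibbs measures as unique KMS equilibrium states of nonlinear Hamiltonian PDEs. \emph{Rev. Mat. Iberoam.} 39 (2023).

\bibitem[BTT18]{BTT18} N. Burq, L. Thomann and N. Tzvetkov. Remarks on the Gibbs measures for nonlinear dispersive equations. \emph{Ann. Fac. Sci. Toulouse Math.} 27 (2018).

\bibitem[CN19]{CN19} R. Chhaibi and J. Najnudel. On the circle, Gaussian Multiplicative Chaos and Beta Ensembles match exactly. arXiv preprint, 2019.

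\bibitem[CT24]{CT24} J. Coe and L. Tolomeo. Sharp quasi-invariance threshold for the cubic Szeg\H{o} equation. arXiv preprint, 2024.

\bibitem[GG10]{GG10} P. G\'erard and S. Grellier. The cubic Szeg\H{o} equation. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 43 (2010).

\bibitem[GG12]{GG12} P. G\'erard and S. Grellier. Invariant tori for the cubic Szeg\H{o} equation. \emph{Invent. Math.} 187 (2012).

\bibitem[GP23]{GP23} P. G\'erard and A. Pushnitski. Unbounded Hankel operators and the flow of the cubic Szeg\H{o} equation. \emph{Invent. Math.} 232 (2023).

\bibitem[Jan97]{Jan97} S. Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

\bibitem[KMV20]{KMV20} R. Killip, J. Murphy and M. Visan. Invariance of white noise for KdV on the line. \emph{Invent. Math.} 222 (2020).

\bibitem[KN04]{KN04} R. Killip and I. Nenciu. Matrix models for circular ensembles. \emph{Int. Math. Res. Not.} (2004), no. 50.

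\bibitem[Nel59]{Nel59} E. Nelson. Analytic vectors. \emph{Ann. of Math.} 70 (1959).

\bibitem[NLS26]{NLS26} Cubic NLS on the circle with white-noise initial data: a strong solution. arXiv:2612.12903, 2026.

\bibitem[Oh11]{Oh11} T. Oh. Remarks on nonlinear smoothing under randomization for the periodic KdV and the cubic Szeg\H{o} equation. \emph{Funkcial. Ekvac.} 54 (2011).

\bibitem[Tz23]{Tz23} N. Tzvetkov. New non degenerate invariant measures for the Benjamin--Ono equation. arXiv:2304.10165, 2023.

\end{thebibliography}

\end{document}
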